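\documentclass[12pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\WY{{\mathcal{WY}}}
\def\W{{\mathcal W}}
\def\eps{\varepsilon}
\def\om{\omega}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Topological rigidity of H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the H\'enon maps $H_{a,b}(x,y)=(1+y-ax^2,bx)$ with the
Wang -- Young parameters near mixing quadratic maps. We prove that no
two of them are topologically conjugate, and that the set of kneading
sequences determines $a$ and $b$. More generally, a conjugacy between
polynomial H\'enon-like maps satisfying a Collet -- Eckmann condition
preserves the Jacobian and the eigenvalues of all periodic points of a
horseshoe.
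\end{abstract}

\section{Introduction}\label{sec:intro}

A quadratic map $q_a(x)=1-ax^2$, $a\le2$, whose periodic orbits are
all repelling is determined by its kneading sequence, so it is
conjugate to no other member of the family \cite{GS,Ly}. This depends
on the family having only one parameter. Among analytic unimodal maps
the conjugacy class has codimension one \cite{ALM}, and the
multipliers of periodic orbits vary along it.

Much less is known for the H\'enon maps
$H_{a,b}(x,y)=(1+y-ax^2,bx)$ with the strange attractors of Benedicks
and Carleson \cite{BC} and of Wang and Young \cite{WY}. Misiurewicz
and \v Stimac \cite{MS} described the dynamics of a Lozi map by
countably many kneading sequences, one for each turning point on the
unstable manifold of a fixed point. Boro\'nski and \v Stimac
\cite{BS} carried this over to the Wang -- Young parameters, and
reduced the conjugacy problem to the comparison of kneading sets. It
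remained open whether different parameters can give conjugate maps, or
equal kneading sets. \v Stimac even asks in \cite[Section~4]{X}
whether any two kneading sequences determine $(a,b)$.

The known topological invariants do not settle this. The modulus of
Palis \cite{P} is one number, and it needs a tangency between
invariant manifolds of periodic points. The invariants of
\cite{LM,HMT} come from period doubling renormalization. The rigidity
theorems of \cite{CD} take the equality of multipliers as a
hypothesis.

We prove that {\it two H\'enon maps with the Wang -- Young parameters
near mixing quadratic maps are conjugate, or have the same kneading
set, only if they are equal} (Theorems~\ref{t:henon}
and~\ref{t:knead}). This includes the classical case of $a$ close to
$2$. Both signs of $b$ are allowed, and there is no genericity
assumption or further exclusion of parameters. Unlike in dimension
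one, the number of parameters plays no role. For the Collet -- Eckmann
maps $(q(x)+by,x)$, with $q$ a polynomial of any degree close to
$q_a$, a conjugacy preserves $b$ and both eigenvalues of every
periodic point of a horseshoe (Theorem~\ref{t:main}). We do not decide
whether two kneading sequences suffice, and we need the Collet --
Eckmann condition for both maps.

The starting point is the idea of \cite{MS} to use all turning points
together, labeled by their backward itineraries. They form a copy of a
stable cross-section of the attractor, lying in the unstable
direction. We magnify small parts of this copy by the dynamics, and
show that two magnified parts can lie on one arc, one being a small
translate of the other. A conjugacy preserves the order on this arc,
so it preserves inequalities between distances, and this makes it
affine on the cross-section. Some tools are borrowed. Limit geometries
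come from \cite{Su,MY}, and Lemma~\ref{l:rough} is a non-integrability
estimate in the spirit of \cite{D}. Magnifying two almost equal
objects is an idea familiar from \cite{F,Le}, and the last step in the
proof of Theorem~\ref{t:main} resembles the matching functions of
\cite{GRH}.

Section~\ref{sec:pre} fixes the class of maps and recalls what we need
from \cite{WY}. In Section~\ref{sec:leaves} we code a family of
unstable arcs, and in Section~\ref{sec:tp} we locate their turning
points. In Section~\ref{sec:conj} we show that a conjugacy respects
this coding. Section~\ref{sec:blow} contains the magnification
argument, and Section~\ref{sec:rig} the main theorems.

\section{Preliminaries}\label{sec:pre}

We call $q_a$ \emph{mixing} if every subinterval of the core $[1-a,1]$
is mapped onto the core by some iterate. For example, $q_2$ is mixing.
Fix $c\in(0,1)$, an integer $d\ge2$, and finitely many
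$a^*\in[3/2,2]$ with $q_{a^*}$ mixing. Then choose, in this order, a
compact set $\mathcal A\subset(1,2)$ in a sufficiently small
neighborhood of those parameters, and sufficiently small numbers
$\eps_0,b_0>0$. We consider the maps
$$F(x,y)=(q(x)+by,\,x),\qquad 0<|b|<b_0,$$
where $q$ is a real polynomial of degree at most $d$, and
$|q-q_a|<\eps_0$ on the complex disc $|x|\le4$ for some
$a\in\mathcal A$. For $q=q_a$, rescaling $y$ turns $F$ into $H_{a,b}$.

We put $\beta=\log(1/|b|)$, $\delta=|b|^{1/4}$ and $K=20$. The number
$K$ bounds the first two derivatives of $F$ for $|x|\le3$. The letter
$C$ denotes constants that do not depend on $q$ and $b$. Unless we say
otherwise, the same holds for the constants in $O(\cdot)$ and
$\asymp$.

Let $I$ be a closed interval slightly larger than the core, mapped by
$q_a$ into its interior. Then $F$ maps $D=I\times[-2,2]$ into its
interior, and $\Lambda=\bigcap_{n\ge0}F^n(D)$ is the attractor. It
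contains one fixed point $X$ and its unstable manifold $W^u$. The
point $X$ is close to $(x_*,x_*)$, where $x_*>0$ is fixed by $q_a$. We
have $x_*<a-1$, since otherwise $[1-a,x_*]$ is invariant for $q_a^2$,
which is not the case for $a=a^*$.

\begin{lem}\label{l:arc}
In a compact set $Z\subset\R^2$ with $F(Z)=Z$, two points are joined
by at most one arc.
\end{lem}

\begin{proof}
The union of the interiors of all simple closed curves in $Z$ is open,
bounded and invariant. Since $F$ contracts area, it is empty.
\end{proof}

{\bf Wang -- Young parameters.} We use \cite[Theorem~1.1]{WY} for the
H\'enon family, in the form recalled in \cite[Theorem~2.1]{BS}. Let
$q_{a^*}$, $a^*\in[3/2,2]$, be a Misiurewicz map. There is $c>0$, and
there are intervals $[a_0,a_1]\subset(1,2)$ arbitrarily near $a^*$,
such that for every small $b\ne0$ and a positive measure set of
$a\in[a_0,a_1]$ the following holds for $H=H_{a,b}$. The attractor is
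the intersection of nested regions $\mathcal R_n=H^n(\mathcal R_0)$.
There are nested \emph{critical regions}, whose components are denoted
by $Q^{(n)}$, and small constants $\delta_0,\varrho\gg|b|$, such that:
\begin{itemize}
\item[(W1)] $Q^{(0)}=\mathcal R_0\cap\{|x|<\delta_0\}$. Each $Q^{(n)}$
is bounded by two vertical segments and two arcs of
$\partial\mathcal R_n$. These arcs have slope and curvature $O(b)$,
length about $\min(2\delta_0,\varrho^n)$, and Hausdorff distance
$O(|b|^{n/2})$.
\item[(W2)] Each component of $Q^{(n-1)}\cap\mathcal R_n$ lies between
two arcs of $\partial\mathcal R_n$ that stretch across $Q^{(n-1)}$,
and contains exactly one $Q^{(n)}$.
\item[(W3)] Each of the two arcs in (W1) contains a point $z$, with
unit tangent vector $\tau$, such that $|DH^j(z)(0,1)|\ge ce^{cj}$ and
$|DH^j(z)\tau|\le(C|b|)^j$ for all $j\ge1$.
\end{itemize}
We take finitely many mixing Misiurewicz maps $q_{a^*}$, a common $c$,
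and the union of their intervals $[a_0,a_1]$ as $\mathcal A$. By $\WY$
we denote the set of all the above parameters with $|b|<b_0$. It has
positive Lebesgue measure.

\section{Leaves and coding}\label{sec:leaves}

Put $\phi(x)=\sqrt{(1-x)/a}$. The inverse branches
$G^\circ_0=\phi\circ\phi$ and $G^\circ_1=-G^\circ_0$ of $q_a^2$ are
univalent and have no zeros for $|x|<a-1$. The Taylor coefficients of
$1-\phi$ are positive, so $|G_s^\circ(x)|\le G_0^\circ(|x|)$. Since
$x_*$ is attracting for $G_0^\circ$, there are $x_*<R_1<R<a-1$,
depending only on $a^*$, such that both branches map the closure of
the complex disc $U=\{|x|<R\}$ into $U_1=\{|x|<R_1\}$. Let
$I_1=[-R_1,R_1]$.

Let $g:U\to\{|y|\le2\}$ be holomorphic and real on the real line. The
first coordinate of $F^2(z,g(z))$ is close to $q_a^2(z)$, so it has
inverse branches $G_{s,g}:U\to U_1$ close to $G_s^\circ$, for $s=0,1$.
They contract the hyperbolic metric of $U$ by a constant factor
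$\vartheta<1$, and $|G_{s,g}'|\ge1/K$. Put
$\Gamma_sg=(q+bg)\circ G_{s,g}$. The graph of $\Gamma_sg$ is contained
in the image under $F^2$ of the graph of $g$.

For two such functions we have on $U$
\begin{align}
\Gamma_1\hat g-\Gamma_0g&=-b\,e^{E},&&|E|\le C,\label{e:gap}\\
\Gamma_s\hat g-\Gamma_sg&=b^2G_{s,g}'\cdot(\hat g-g)\circ G_{s,g}
\cdot e^{E},&&|E|\le C|b|\sup|\hat g-g|,\label{e:step}
\end{align}
with $E$ holomorphic and real on the real line. Indeed, let $z,\hat z$
be the values at $x$ of the two inverse branches, and $y,\hat y$ the
values of the two new functions. Then
$q(y)+bz=x=q(\hat y)+b\hat z$, so $A(\hat y-y)=-b(\hat z-z)$, where
the divided difference $A$ of $q$ is close to $-2a\phi(x)$. In the
first case $\hat z-z$ is close to $-2G_0^\circ(x)$, which
gives~\eqref{e:gap}. In the second case also
$\hat y-y=B(\hat z-z)+b(\hat g-g)(z)$, where $B$ is a divided
difference of $q+b\hat g$. Hence
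$\hat y-y=b^2(\hat g-g)(z)/(AB+b)$, and $AB+b$ differs from
$1/G'_{s,g}(x)$ by $O(b\sup|\hat g-g|)$.

{\bf Leaves.} By~\eqref{e:step}, $\Gamma_0$ has a fixed point
$g_\emptyset$. Its graph is a local unstable manifold of $X$. For
words $w$ in the letters $0,1$ define
$$g_{sw}=\Gamma_sg_w,\qquad G_{sw}=G_w\circ G_{s,g_w},\qquad
G_\emptyset=\mathrm{id},\qquad r_w=b^{2|w|}|G_w'(0)|.$$
The real graph of $g_w$ is an arc of $W^u$, which we call a
\emph{leaf}. The word $w$ records its backward itinerary, the most
recent letter first, and plays the role of the arc-code of \cite{MS}.
Note that $g_{w0}=g_w$. By the Koebe theorem
$|G_w'|\asymp|G_w'(0)|$ on $U_1$, and
$K^{-|w|}\le|G_w'(0)|\le C\vartheta^{|w|}$.

A \emph{pair} $\pi=(\om,\om')$ consists of two words which differ by
more than final zeros. We write $g_\pi=g_\om-g_{\om'}$,
$w\pi=(w\om,w\om')$ and $\iota=(1,\emptyset)$.

\begin{lem}\label{l:leaves}
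For every pair $\pi$ the function $g_\pi$ has no zeros, and
$|g_\pi'/g_\pi|\le C$ on $U_1$. Moreover, on $U_1$, with
$G=G_{s,g_w}$,
\begin{align}
g_{sw\pi}&=b^2G'\cdot g_{w\pi}\circ G\cdot e^{E},&&
|E|,|E'|\le C|b|(Cb^2)^{|w|},\label{e:one}\\
g_{w\pi}&=b^{2|w|}G_w'\cdot g_\pi\circ G_w\cdot e^{E},&&
|E|\le C|b|,\quad|E'|\le C|bG_w'|.\label{e:many}
\end{align}
\end{lem}

\begin{proof}
A bounded holomorphic function on $U$ has bounded derivative with
respect to the hyperbolic metric. Thus the first statement follows
from~\eqref{e:gap} and~\eqref{e:step} by induction on the common
beginning of $\om$ and $\om'$, since $\vartheta<1$. Next,
$|g_{w\om}-g_w|\le C(Cb^2)^{|w|}$ for every $\om$. Therefore replacing
$G_{s,g_{w\om'}}$ by $G$ in~\eqref{e:step} changes $E$ by at most
$C|b|(Cb^2)^{|w|}$. With the Cauchy estimate this
gives~\eqref{e:one}. Iterating it, and using $|G'|\ge1/K$, we
get~\eqref{e:many}.
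\end{proof}

In particular $|g_{w\pi}|\asymp r_w|g_\pi|$ on $I_1$, and so
\begin{equation}\label{e:r}
r_{wv}\asymp r_wr_v,\qquad |b|^3\le r_{ws}/r_w\le|b|.
\end{equation}
The next lemma says that the ratios of distances between leaves
remember the word $w$ with a precision that does not depend on $b$.
Given pairs $\pi,\pi'$, put $L_w=\log|g_{w\pi}/g_{w\pi'}|$.

\begin{lem}\label{l:rough}
Let $x,\hat x\in I_1$.
\begin{itemize}
\item[(a)] If $w$ and $\hat w$ end with $v$, then
$|L_w(x)-L_{\hat w}(\hat x)|\le C|G_v'(0)|$.
\item[(b)] There are words $\alpha_0,\alpha_1$ of the same length, at
most $C$, with the following property. If $\pi=\alpha_0\pi_0$,
$\pi'=\alpha_1\pi_1$, $w$ ends with $0v$ and $\hat w$ ends with $1v$,
then $|L_w(x)-L_{\hat w}(\hat x)|\ge|G_v'(0)|/C$.
\end{itemize}
\end{lem}

\begin{proof}
By~\eqref{e:one}, $L_w(x)=L_v(z)+O(|b|(Cb^2)^{|v|})$ for some
$z\in I_1$, and similarly for $\hat w$ with some $\hat z$.
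By~\eqref{e:many}, $L_v'=G_v'\cdot(L_\emptyset'\circ G_v+O(b))$. This
proves (a). In (b) the points $z,\hat z$ lie in the images of
different branches, so $|z-\hat z|\ge1/C$. Thus it is enough to
arrange that $|L_\emptyset'|\ge1/C$ on $I_1$.

Let $\chi_s$ be the Koenigs linearization of $G_s^\circ$ on $U$, and
let $\nu_s=\chi_s''/\chi_s'$. Suppose that $\nu_0\equiv\nu_1$. Then
$\chi_0$ conjugates both branches to affine maps, with slopes
$\lambda_0=(2ax_*)^{-2}$ and $\lambda_1=1/(4-4a)$. Since
$G_1^\circ=-G_0^\circ$, we get
$\chi_0(-z)=(\lambda_1/\lambda_0)\chi_0(z)+\mathrm{const}$ on
$G_0^\circ(U)$, and hence on $U$. Differentiation at $0$ gives
$\lambda_1=-\lambda_0$. Together with $ax_*^2=1-x_*$ this yields
$a=2$, which is excluded.

So $\nu_0-\nu_1$ has finitely many zeros in $I_1$. Let
$G^\circ_{v_0}$ be the composition of the branches $G_s^\circ$ that
corresponds to $G_{v_0}$, and choose $v_0$ so that
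$G^\circ_{v_0}(I_1)$ contains none of these zeros. Put
$\alpha_s=v_0s^N$. By~\eqref{e:many},
$$L_\emptyset'=G_{\alpha_0}''/G_{\alpha_0}'
-G_{\alpha_1}''/G_{\alpha_1}'+O(\vartheta^N).$$
If $N$ is large and then $\eps_0,b_0$ are small, this is close to
$(G_{v_0}^\circ)'\cdot(\nu_0-\nu_1)\circ G_{v_0}^\circ$. The same
words work for nearby $a$, and $\mathcal A$ is compact.
\end{proof}

{\bf Limit geometries.} Mark a point $t_w\in I_1$ for every leaf (it
will be specified in the next section), and put
$$k_w(\om)=\frac{g_{w\om}-g_w}{g_{w1}-g_w}(t_w),\qquad
\ell_w(\pi)=-\log|k_w(\om)-k_w(\om')|.$$
For a left-infinite word $u$ we write $w\to u$ if $w$ and $u$ have
longer and longer common endings. By Lemma~\ref{l:rough}(a), the
limits $k_u$ and $\ell_u$ exist. Moreover, $\ell_u(\pi)$ is H\"older
continuous in $u$, uniformly in $\pi$, and Lemma~\ref{l:rough} holds
also for $L_u=\ell_u(\pi')-\ell_u(\pi)$.

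By~\eqref{e:gap} and~\eqref{e:step}, the numbers $k_u(\om)$ are
arranged in the parity-lexicographical order of the sequences
$\om00\dots$, in which the letter $1$ reverses the order. This order
does not depend on $u$ or $F$. The smallest number is
$k_u(\emptyset)=0$ and the largest is $k_u(1)=1$. We have
\begin{equation}\label{e:resc}
k_u(v\om)=k_u(v)+\bigl(k_u(v1)-k_u(v)\bigr)k_{uv}(\om).
\end{equation}
Let $J_u(v)$ be the interval with endpoints $k_u(v)$ and $k_u(v1)$.
Its length is $\asymp r_v$. Different words $v$ of the same length
give disjoint intervals.

\section{Turning points}\label{sec:tp}

We call $F$ a \emph{Collet -- Eckmann map} if for every leaf there is
$t_w\in I_1$ such that at $T_w=F(t_w,g_w(t_w))$ we have
$$|DF^n(T_w)(1,0)|\ge ce^{cn}\quad(n\ge0),\qquad DF^n(T_w)\tau\to0,$$
where $\tau$ is tangent to $W^u$. The points $T_w$ are the
\emph{turning points}.

\begin{lem}\label{l:wy}
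The H\'enon maps with parameters in $\WY$ are Collet -- Eckmann maps.
\end{lem}

\begin{proof}
A leaf lies in every $\mathcal R_n$ and crosses $Q^{(0)}$. By (W2) and
induction, it crosses nested components $Q^{(n)}$ from left to right.
The points of (W3) on their boundaries converge to a point $z$ of the
leaf. By (W1), the leaf and the boundary arcs are $O(|b|^{n/2})$-close
over a length about $\varrho^n$. Their curvatures are bounded, so the
tangent directions converge too. Thus (W3) holds at $z$ for the
tangent to the leaf. Finally, $DH(z)(0,1)=(1,0)$, and passing from $H$
to $F$ does not shorten vectors.
\end{proof}

From now on all maps are Collet -- Eckmann maps. The next lemma is a
version of the construction of stable curves in \cite{BC,MV}.

\begin{lem}\label{l:stable}
Let $P\in D$, $1\le N\le\infty$, and assume that the vectors
$e_j=DF^j(P)(1,0)$ satisfy $|e_j|\ge c/2$ for $j\le N$. Then there is
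a holomorphic graph $x=\sigma(y)$, $|y|<3$, real for real $y$ and
passing through $P$, with the following property. For each of its
points $Q$ and $0\le j\le N$, the first coordinates of $F^j(Q)$ and
$F^j(P)$ differ by at most $\delta^{j+2}$, and
$|DF^j(Q)(1,0)-e_j|\le|e_j|/10$.
\end{lem}

\begin{proof}
Let $(\xi_j,\eta_j)$ be the coordinates of $F^j(Q)-F^j(P)$ in the
positive orthonormal frame with first vector $e_j/|e_j|$, and let
$d_j$ be its usual first coordinate. In these frames $DF$ is
triangular, with diagonal entries $|e_{j+1}|/|e_j|$ and
$-b|e_j|/|e_{j+1}|$. The third entry $\kappa_j$ satisfies
$|\kappa_j|\le K$ and $|\kappa_0|\le|b|$. The nonlinear terms
$f_j,\hat f_j$ are functions of $d_j$, bounded by $K|d_j|^2$. Given
$\eta_0$ with $|\eta_0|\le5$, we get an orbit by solving
\begin{align*}
\eta_n&=\frac{(-b)^n\eta_0}{|e_n|}
+\sum_{j<n}(-b)^{n-j-1}\frac{|e_{j+1}|}{|e_n|}\hat f_j,\\
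\xi_n&=-\sum_{n\le j<N}\frac{|e_n|}{|e_{j+1}|}(\kappa_j\eta_j+f_j).
\end{align*}
If $|d_j|\le\delta^{j+2}$ for all $j$, these formulas give
$|\xi_0|\le C\delta^4$ and $|\xi_n|+|\eta_n|\le C^n\delta^{2n+2}$ for
$n\ge1$. So they map the unit ball of the norm
$\sup|d_j|\delta^{-j-2}$ into the ball of radius $C\delta$. The same
estimates for differences show that this map is a contraction. Its
fixed point is holomorphic in $\eta_0$, and defines $\sigma$.

The triangular form also gives
$\|DF^{n-j}(F^j(P))\|\le C^{j+1}|e_n|$. Exchanging the factors of
$DF^n(P)$ for those of $DF^n(Q)$ one by one, we obtain
$$\|DF^n(Q)-DF^n(P)\|\le\sum_{j<n}C^{j+2}|e_n|\cdot K\delta^{j+2}\cdot
K^j\le|e_n|/10.\qedhere$$
\end{proof}

We call the real part of this graph over $[-2,2]$ a \emph{stable curve
of order $N$}. It has $|\sigma'|,|\sigma''|\le C\delta^2$, and its
$j$th image has diameter at most $4\delta^{j+1}$ for $1\le j\le N$.

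Let $\Sigma_w=\{x=\sigma_w(y)\}$ be the stable curve of infinite order
through $T_w$. Only one direction at $T_w$ is contracted, so
$\Sigma_w$ is tangent to $W^u$ there. Hence the function
$$\varphi_w=q+bg_w-\sigma_w,$$
whose second derivative is close to $-2a$, has on $I_1$ the maximum
$0$ at $t_w$. In particular, $T_w$ is close to $(1,0)$.

\begin{lem}\label{l:hol}
For every $w$ and $C\le N<\infty$ there is a function $\mu$ on
$[-2,2]$, with $|\mu|\ge c/2$, $|\mu'|\le CK^{2N}$ and
$\mu(y)/\mu(y')\in[1/2,2]$, such that the following holds. If
$x=\sigma(y)$ is a stable curve of order at least $N$ and
$\eta=|\sigma-\sigma_w|(y_0)\le K^{-3N}$, then for all $y\in[-2,2]$
$$\mu(y)(\sigma-\sigma_w)(y)=\mu(y_0)(\sigma-\sigma_w)(y_0)
+O(K^{2N}\eta^2+\delta^N).$$
In particular, two curves $\Sigma_w$ are equal or disjoint.
\end{lem}

\begin{proof}
Let $f$ be a coordinate of $F^N$ with
$|\partial_xf(T_w)|\ge|e_N|/\sqrt2$, and put
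$\mu(y)=\partial_xf(\sigma_w(y),y)$. The second derivatives of $f$ on
$D$ are at most $K^{2N}$. This and Lemma~\ref{l:stable} give the
properties of $\mu$. On each of the two curves $f$ is constant up to
$O(\delta^N)$. Apply the Taylor formula to
$f(\sigma(y),y)-f(\sigma_w(y),y)$. By continuity in $y$, the distance
between the curves stays below $3\eta+C\delta^N$, and the estimate
follows. For the last statement take $\eta=0$ and $N\to\infty$.
\end{proof}

We slide the turning points to the $x$-axis by putting
$p_w=\sigma_w(0)$. The result is an almost affine copy of a
cross-section of the leaves.

\begin{lem}\label{l:pos}
For $|w|\ge C$ there is $\rho_w$, with $|\rho_w|\asymp b^2r_w$, such
that for all words $\om$
$$p_{w\om}=p_w+\rho_w\bigl(k_w(\om)+O(r_w^{1/4})\bigr).$$
\end{lem}

\begin{proof}
The function $\varphi_{w\om}-\varphi_w$ is nonnegative at $t_{w\om}$
and nonpositive at $t_w$. So at some $y_0$ between these points
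$$(\sigma_{w\om}-\sigma_w)(y_0)=b(g_{w\om}-g_w)(y_0)=O(b^2r_w).$$
Apply Lemma~\ref{l:hol} with $N=40|w|$. By~\eqref{e:r},
$K^{3N}\le r_w^{-1/4}$ and $\delta^N\le b^2r_w^2$. We get
$\sigma_{w\om}-\sigma_w=O(r_w)$ on $[-2,2]$. The second derivative of
this difference is bounded, so the first one is $O(r_w^{1/2})$. Hence
$t_{w\om}-t_w=O(r_w^{1/2})$. Replacing $y_0$ by $t_w$ therefore
changes $\mu\cdot(g_{w\om}-g_w)$ by a factor $1+O(r_w^{1/4})$. Now
take $y=0$ in Lemma~\ref{l:hol} and
$\rho_w=b\,g_{w\iota}(t_w)\mu(t_w)/\mu(0)$.
\end{proof}

\section{Conjugacies}\label{sec:conj}

Let $\tilde F$ be a second Collet -- Eckmann map. We mark its objects
with a tilde. By a \emph{conjugacy} we mean a continuous injective map
$h$ from a forward invariant neighborhood of $\Lambda$ to the plane,
with $h\circ F=\tilde F\circ h$ and $h(X)=\tilde X$. The last
condition holds automatically if $h(\Lambda)=\tilde\Lambda$. It also
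holds for the H\'enon maps, since their other fixed point has a
positive unstable eigenvalue. We extend $h$ by the dynamics to the
basin of $\Lambda$. It is an open map, so it sends the invariant
manifolds of $X$ onto those of $\tilde X$.

Let $S$ be the stable curve of infinite order through $X$. Then
$F^{-1}(S)\cap D$ consists of $S$ and of an almost vertical curve
$S^-$ near $x=-x_*$. A point of $D$ is mapped to the right of $S$
exactly when it lies in the strip between $S^-$ and $S$. The short
arcs $F(S),F(S^-)\subset S$ lie near $X$ and near $(x_*,-x_*)$,
respectively. Let $\gamma_w$ be the part of the leaf of $w$ in the
closed strip, and let $\gamma=\gamma_\emptyset$. The arc $F(\gamma)$
joins $X$ to a point $Q_0\in F(S^-)$. Together with $S$ it bounds a
closed disc $\Delta$.

\begin{lem}\label{l:code}
After composing $h$ with an integer power of $\tilde F$, we have
$h(\Delta)=\tilde\Delta$ and $h(\gamma_w)=\tilde\gamma_w$ for all $w$,
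with right endpoints going to right endpoints.
\end{lem}

\begin{proof}
By a \emph{bigon} we mean a closed disc bounded by arcs
$[X,Q]^u\subset W^u$ and $[X,Q]^s\subset W^s(X)$ that meet only at
their endpoints, such that the points of $W^u$ just beyond $X$ and $Q$
are outside the disc. Clearly $\Delta$ is a bigon, and $h$ maps it to
a bigon. We claim that every bigon is an iterate of $\Delta$.

The orbit of $Q$ enters $S$ at some first time, so we may assume that
$Q\in F(S^-)$. The part of the $x$-axis to the left of $S$ misses
$F(D)\supset W^u$. Therefore the bigon is adjacent to $[X,Q]^s$ from
the right. By the condition at $X$, the arc $[X,Q]^u$ leaves $X$ to
the right, so it lies in the branch of $W^u$ that contains $Q_0$. It
cannot contain $F^2(Q_0)$, which is an interior point of $[X,Q]^s$.
Thus $Q\in F^3(\gamma)$. Since $1-a<-x_*$, the arc $F^2(\gamma)$ meets
$S^-$ exactly twice, transversally. This leaves two possibilities:
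$Q=Q_0$, or $Q$ is a point where $W^u$ crosses $S$ from left to right.
In the second case $W^u$ enters the bigon after $Q$. This proves the
claim.

By the claim for $\tilde F$, we may assume that
$h(\Delta)=\tilde\Delta$, and then $h(\gamma)=\tilde\gamma$. We have
$b(g_w-g_\emptyset)\le0$ by~\eqref{e:gap} and~\eqref{e:step}, so
$F(\gamma_w)\subset\Delta$ for all $w$. Hence
$F^2(\gamma_w)\cap F^{-1}(\Delta)$ has exactly two components,
$\gamma_{0w}$ and $\gamma_{1w}$. Their right endpoints are the images
of the right and the left endpoint of $\gamma_w$, respectively. The
lemma follows by induction.
\end{proof}

We keep this normalization. Let $V\subset S$ and $V^-\subset S^-$ be
the arcs between the endpoints of $\gamma$ and $\gamma_1$. We call a
set \emph{wide} if it meets both $V$ and $V^-$. A set is wide if and
only if its image under $h$ is, and wide sets have diameter larger
than $1/2$.

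If the projection of an arc $Z\subset D$ to the $x$-axis contains
$I_1$, then $F^4(Z)$ is wide. Indeed, for every constant function $g$
the graph of $\Gamma_0\Gamma_1g$ lies between the graphs of
$g_\emptyset$ and $g_1$, by~\eqref{e:gap} and~\eqref{e:step}. So each
of $F^{-4}(V)$ and $F^{-4}(V^-)$ contains a curve that crosses
$I_1\times[-2,2]$ from bottom to top.

\begin{lem}\label{l:chord}
Let $J$ be the subarc of $F(\gamma)$ from $T=T_\emptyset$ to a point
$P\ne T$. Let $\xi$ be the length of its projection to the $y$-axis,
and let $\lambda=\log(4/\xi)$.
\begin{itemize}
\item[(a)] For some $1\le n\le C\lambda$ the projection of $F^n(J)$ to
the $x$-axis contains $[-R,R]$.
\item[(b)] There is an arc $Z\subset\Delta$ from $P$ to a point of
$F(\gamma)$ on the other side of $T$, such that
$\diam F^n(Z)\le\delta$ for $1\le n\le\beta\lambda/C$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Put $f_n(t)=F^n(\sigma_\emptyset(t)+\varphi_\emptyset(t),t)$. By
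Lemma~\ref{l:stable} and the Cauchy estimate,
$$f_n''(t_\emptyset)=\varphi_\emptyset''(t_\emptyset)DF^n(T)(1,0)
+O(\delta^{n+1}),$$
so $|f_n''(t_\emptyset)|\ge ce^{cn}$. For $i\ge3$ let $m_i$ be the
largest $m$ such that the images of the complex disc
$|t-t_\emptyset|<2^{-i}$ under $f_0,\dots,f_m$ have diameter at most
$1$. Then $m_i\le C_1i$, where $C_1$ depends only on $c$. Let
$i_1\ge3$ be minimal with $2^{-i_1}\le\xi$. For some $i\in[i_1,2i_1)$
we have $m_{i+1}-m_i\le2C_1$. The map
$\zeta\mapsto f_{m_i}(t_\emptyset+2^{-i}\zeta)$ is bounded on the unit
disc, and the image of $|\zeta|<1/2$ has diameter at least
$K^{-2C_1-1}$. By Montel's theorem, the image of either real radius
has diameter at least $2\eta$, where $\eta>0$ depends only on $c$.

Thus the projection of $F^{m_i}(J)$ or of $F^{m_i-1}(J)$ to the
$x$-axis has length at least $\eta$. A fixed iterate of $q_{a^*}$ maps
every subinterval of the core of length $\eta/2$ onto the core, and
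$R<a^*-1$. Since $\mathcal A$ was chosen close to the parameters $a^*$
after $c$ was fixed, (a) follows.

(b) Let $\xi_0$ be a small constant. If $\xi\ge\xi_0$, let $Z$ be the
part in $\Delta$ of the horizontal translate of $S$ through $P$. Then
$\diam F^n(Z)\le CK^n\delta^2$ for $n\ge1$.

If $\xi<\xi_0$, the horizontal distance from $P$ to $\Sigma_\emptyset$
is $\eta\asymp\xi^2$. Take the largest $N$ with $\eta\le K^{-3N}$, so
that $N\asymp\lambda$. For $j\le N$ we have
$|DF^j(P)(1,0)|\ge0.9c-K^{2N}\eta\ge c/2$. Hence there is a stable
curve of order $N$ through $P$. By Lemma~\ref{l:hol} it lies to the
left of $\Sigma_\emptyset$. Let $Z$ be its part in $\Delta$. Then
$\diam F^n(Z)$ is at most $4\delta^2$ for $1\le n\le N$, and at most
$4K^n\delta^{N+1}$ for $n>N$.

In both cases $T$ lies to the right of the chosen curve. By concavity,
$Z$ is an arc with endpoints on different sides of $T$.
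\end{proof}

\begin{lem}\label{l:match}
We have
\begin{equation}\label{e:match}
\lim_{n\to\infty}\ \sup_w\,|h(F^n(T_w))-\tilde F^n(\tilde T_w)|=0.
\end{equation}
\end{lem}

\begin{proof}
First we show that $h(T)=\tilde T$. Otherwise apply
Lemma~\ref{l:chord} to $P=h^{-1}(\tilde T)$, obtaining $J$, $\lambda$,
$n$ and $Z$. The endpoints of $h(Z)$ bound a subarc
$\tilde J\supset h(J)$ of $\tilde F(\tilde\gamma)$, and one of them is
$\tilde T$. Apply Lemma~\ref{l:chord}(a) to $\tilde J$, obtaining
$\tilde\lambda$ and $\tilde n$. Since $F^{n+4}(J)$ is wide, so is
$\tilde F^{n+4}(\tilde J)$. As $\tilde F$ is $K$-Lipschitz, we get
$\tilde\lambda\le C\lambda$, and so $\tilde n\le C\lambda$.

By Lemma~\ref{l:chord}(b), every interior point of $\tilde J$ is
joined in $\tilde\Delta$ to a boundary point outside $\tilde J$ by an
arc whose $\tilde n$th image has diameter at most $\tilde\delta$. Such
an arc meets $h(Z)$. Therefore the projection of
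$\tilde F^{\tilde n}(h(Z))$ contains $I_1$. Thus
$\tilde F^{\tilde n+4}(h(Z))$ is wide, and so is $F^{\tilde n+4}(Z)$.
This contradicts Lemma~\ref{l:chord}(b), because $\beta$ is large.

Now let $g_w\ne g_\emptyset$. Then $T_w$ is an interior point of
$\Delta$, so by Lemma~\ref{l:hol} the curve $\Sigma_w$ lies to the
left of $\Sigma_\emptyset$. Hence $Z_w=\Sigma_w\cap\Delta$ is a
crosscut of $\Delta$ that separates $T$ from $S\cap\Delta$. The arc
$F(\gamma_w)$ touches $Z_w$ and does not enter the side containing
$T$. Consequently both crosscuts $h(Z_w)$ and $\tilde Z_w$ separate
$\tilde T$ from $\tilde S\cap\tilde\Delta$, and
$\tilde F(\tilde\gamma_w)$ touches both without passing beyond either.
If they were disjoint, one of them would lie beyond the other, which
is impossible. So they intersect. The diameters of $F^n(Z_w)$ and
$\tilde F^n(\tilde Z_w)$ tend to $0$ uniformly in $w$, and $h$ is
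uniformly continuous on $D$. This proves~\eqref{e:match}.
\end{proof}

{\bf Matchings.} A \emph{matching} is a continuous injective map
$h:\Lambda\to\R^2$ that satisfies $h\circ F=\tilde F\circ h$
and~\eqref{e:match}. We have shown that every conjugacy gives a
matching. In what follows we assume only that $h$ is a matching.

\section{Blow-ups}\label{sec:blow}

For a long word $w$ let $m(w)$ be the largest $m$ such that for every
$j\le m$ the images of the complex disc $|\zeta|<4$ under both maps
$$\zeta\mapsto F^j(p_w+\rho_w\zeta,0),\qquad
\zeta\mapsto\tilde F^j(\tilde p_w+\tilde\rho_w\zeta,0)$$
have diameter at most $1$. For $j=m(w)$ we denote these maps by
$\Psi_w$ and $\tilde\Psi_w$. By Lemma~\ref{l:pos}, the disc belonging
to $ws$ lies in the part $|\zeta|<2$ of the disc belonging to $w$.
Hence $m(ws)\ge m(w)$. The derivative of $F^j$ at $(p_w,0)$ grows
exponentially by Lemma~\ref{l:stable}. Together with the Cauchy
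estimate and~\eqref{e:r}, this gives
\begin{equation}\label{e:m}
|w|\le m(w)\le C\beta|w|.
\end{equation}

We call $w$ \emph{$L$-good} if $m(ws)-m(w)\le L$ for some letter $s$.
Then the image of $|\zeta|<2$ under $\Psi_w$ or $\tilde\Psi_w$ has
diameter at least $K^{-L-1}$. An \emph{$L$-blow-up} is a limit
$(u,\Psi,\tilde\Psi)$ of triples $(w,\Psi_w,\tilde\Psi_w)$, where the
words $w$ are $L$-good and $|w|\to\infty$. By Montel's theorem the set
of $L$-blow-ups is compact. The maps $\Psi$ and $\tilde\Psi$ send
$(-4,4)$ into $\Lambda$ and $\tilde\Lambda$. By Lemma~\ref{l:pos}
and~\eqref{e:match},
\begin{equation}\label{e:conj}
h(\Psi(k_u(\om)))=\tilde\Psi(\tilde k_u(\om))\quad\text{for all }\om.
\end{equation}
One of $\Psi,\tilde\Psi$ is nonconstant, so by~\eqref{e:conj} both
are.

\begin{lem}\label{l:key}
There is $L$ such that for arbitrarily small $\tau>0$ there are
$L$-blow-ups $(u,\Psi,\tilde\Psi)$ and $(u,\Psi^*,\tilde\Psi^*)$ with
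$\Psi^*(\zeta)=\Psi(\zeta+\tau)$ for $\zeta\in[0,1]$.
\end{lem}

\begin{proof}
The maps are fixed and an integer $l$ tends to infinity. In this proof
$O(\cdot)$ and $\asymp$ may depend on the maps, but not on $l$. The
constants $C$ remain independent of $b$. Put
$$\eps=|b|^l,\qquad n_0=\Bigl\lfloor\frac{l\beta}{4\log K}\Bigr\rfloor,
\qquad\theta=\frac{\log2}{5\log K}.$$
Then $2^{n_0}\ge\eps^{-\theta}$, $K^{-3n_0}\ge\eps^{3/4}$ and
$n_0\ge100\,l$.

{\it Choice of words.} For words $v,v'$ let $\om_1,\dots,\om_4$ be
$$v\alpha_00v',\quad v\alpha_01v',\quad v\alpha_10v',\quad
v\alpha_11v',$$
where $\alpha_0,\alpha_1$ come from Lemma~\ref{l:rough}, $|v|=l$ and
$|\om_\nu|=5l$. We claim that for some $n\in[n_0,2n_0)$ and some
$v,v'$, at least half of the words $w$ of length $n$ satisfy
\begin{equation}\label{e:typ}
|\Psi_w'(k_w(v))|\ge\eta,\qquad
m(w\om_\nu)-m(w)\le C_2\beta l\quad(\nu=1,\dots,4).
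\end{equation}
Here $\eta>0$ is independent of $l$, and $C_2$ also of $b$.

Let $\bar m_n$ be the mean of $m$ over the words of length $n$. It is
nondecreasing and at most $C\beta n$. Averaging over
$n\in[n_0,2n_0)$, we find $n$ with $\bar m_{n+1}-\bar m_n\le C\beta$
and $\bar m_{n+5l}-\bar m_n\le C\beta l$. Choose $w,v,v'$ at random,
and recall that $|\alpha_s|\le C$. By the Markov inequality, with
probability at least $0.9$ the word $w$ is $C\beta$-good and the
second part of~\eqref{e:typ} holds. For each blow-up, $\Psi'$ has
finitely many zeros in $[0,1]$, so they meet less than a tenth of the
intervals $J_u(v_0)$ with $v_0$ of a suitable length. By compactness
there is $\eta$ such that for every long $C\beta$-good $w$ the first
part of~\eqref{e:typ} holds for nine tenths of the words $v$. The
claim follows by Fubini's theorem.

{\it Many curves almost coincide.} Write $\Psi_w=(x_w,y_w)$. Keeping
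half of our words, and exchanging the roles of the coordinates if
necessary, we may assume that $|x_w'(k_w(v))|\ge\eta/2$. Then near
$k_w(v)$ the map $\Psi_w$ parametrizes a graph $y=f_w(x)$. The
function $f_w$ is bounded and holomorphic in a disc of a fixed radius,
centered at $x_w(k_w(v))$. Choose an interval $Y$ of length
$\eps^{\theta/10}$ containing as many centers as possible, and keep
only those words.

Let $A>1$ be an integer with $K^{C_2\beta l}\le\eps^{1-A}$, and let
$N=\lceil10A/\theta\rceil$. Both can be taken independent of $b$ and
$l$. Put $j=2Al$. Since $b$ is small, $j\le n\le m(w)$, so our real
graphs lie in $F^j(D)$. This set is given by four polynomial
inequalities of degree at most $d^j$, so every line meets it in
$O(d^j)$ intervals. Its area is $O(\eps^{2A})$, so the lines
$x=\mathrm{const}$ that meet it in length larger than $\eps^A$ form a
set of measure $O(\eps^A)$. Choose $N$ other lines through $Y$, at
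mutual distances $\asymp|Y|$. Sort the words by the intervals in which
their graphs meet these lines. For $w,\hat w$ in the same class,
$|f_w-f_{\hat w}|\le\eps^A$ at the $N$ nodes. Since $|Y|^N\le\eps^A$,
the Lagrange interpolation formula with remainder gives
\begin{equation}\label{e:close}
f_w-f_{\hat w}=O(\eps^A)\quad\text{within distance $O(|Y|)$ of }Y.
\end{equation}

Sort the words further by their last $l$ letters, by the value of
$x_w'(k_w(v))$ up to $1/l$, and by all numbers $m(w\om)-m(w)$, where
$\om$ is a beginning of some $\om_\nu$. The latter numbers form four
nondecreasing sequences of $5l$ integers in $[0,C_2\beta l]$.
Altogether there are at most $(C\beta)^{Cl}$ classes. This is less
than $\eps^{-\theta/10}=e^{\theta\beta l/10}$, because $\beta$ is
large. So some class $\W$ has at least $\eps^{-\theta/2}$ elements.

{\it The turning points do not coincide.} Put
$\xi_{w,\nu}=x_w(k_w(\om_\nu))$. The four points $k_w(\om_\nu)$ lie
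within $O(r_v)$ of $k_w(v)$, and $\eps^3\le r_v\le\eps$. Therefore
$$\log\left|\frac{\xi_{w,1}-\xi_{w,2}}{\xi_{w,3}-\xi_{w,4}}\right|
=L_{wv}(t_w)+O(\eps),$$
where $L_{wv}$ is formed with pairs as in Lemma~\ref{l:rough}(b), and
both differences on the left are $\asymp r_v$ in absolute value. By
that lemma, the numbers $L_{wv}(t_w)$ for different $w$ differ by at
least $K^{-n-l}/C\ge\eps^{3/4}/C$. Hence the vectors
$(\xi_{w,\nu})_\nu$, $w\in\W$, lie in different cubes of the grid of
size $\eps^4$. Some coordinate must then visit at least
$\eps^{-\theta/8}$ intervals of the grid. We obtain $\om=\om_\nu$ and
at least $\eps^{-\theta/9}$ words $w\in\W$ for which the points
$\xi_w=\xi_{w,\nu}$ are $\eps^4$-separated.

{\it Choice of the scale.} Let $\om^i$ be the beginning of $\om$ of
length $i$, and let $r_i=r_{\om^i}$. Call $i<5l$ \emph{splitting} if
some distance $|\xi_w-\xi_{\hat w}|$ belongs to $(r_{i+1},r_i]$. Let
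$N_i$ be the largest number of points $\xi_w$ in an interval of length
$r_i$. Then $N_0\ge\eps^{-\theta/9}$ and $N_{5l}=1$. We always have
$N_i\le|b|^{-4}N_{i+1}$, and $N_i=N_{i+1}$ if $i$ is not splitting. So
at least $\theta l/36$ indices are splitting.

Put $L=40C_2\beta/\theta$. By~\eqref{e:typ}, the inequality
$m(w\om^{i+1})-m(w\om^i)\le L$ fails for at most $\theta l/40$ indices
$i$, and they are the same for all $w\in\W$. Fix an integer $M>0$. For
large $l$ we can therefore find $i$, $w$ and $\hat w$ such that
$W=w\om^i$ and $\hat W=\hat w\om^i$ are $L$-good and
\begin{equation}\label{e:split}
r_{i+M+1}<|\xi_{\hat w}-\xi_w|\le r_{i+M}.
\end{equation}
In particular, for fixed $M$ we have $r_i=O(|Y|)$.

{\it Passing to the limit.} Let $m'=m(W)-m(w)=m(\hat W)-m(\hat w)$.
Then $\Psi_W=F^{m'}\circ\Psi_w\circ B$, where
$B(\zeta)=(p_W-p_w+\rho_W\zeta)/\rho_w$. The same holds with hats.
Write $\om=\om^i\om'$. By Lemma~\ref{l:pos},
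$$B(k_W(\om'))=k_w(\om)+O(\eps^{25}),\qquad
B'=k_w(\om^i1)-k_w(\om^i)+O(\eps^{25}),$$
while $|B'|\asymp r_i\ge\eps^{15}$. The words $w,\hat w$ have the same
last $l$ letters. So by Lemma~\ref{l:rough}(a), $\hat B'/B'\to1$ and
$k_{\hat W}(\om')-k_W(\om')\to0$. With $\lambda=x_w'(k_w(v))B'$ we
get, uniformly for real $|\zeta|\le3$,
\begin{align*}
x_w(B(\zeta))&=\xi_w+\lambda(\zeta-k_W(\om'))+o(r_i),\\
x_{\hat w}(\hat B(\zeta))&=\xi_{\hat w}+\lambda(\zeta-k_W(\om'))
+o(r_i).
\end{align*}
Pass to a subsequence along which $(\xi_{\hat w}-\xi_w)/\lambda$
converges to some $\tau$. By~\eqref{e:split} and~\eqref{e:r},
$\tau\ne0$ and $\tau=O(|b|^M)$, with a constant independent of $M$.

Let $M$ be large and $\zeta\in[0,1]$. Then
$x_{\hat w}(\hat B(\zeta))=x_w(B(\zeta'))$ for some
$\zeta'=\zeta+\tau+o(1)$. By~\eqref{e:close}, the points
$\Psi_{\hat w}(\hat B(\zeta))$ and $\Psi_w(B(\zeta'))$ of $D$ are at
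distance $O(\eps^A)$. Since $K^{m'}\le\eps^{1-A}$, we obtain
$\Psi_{\hat W}(\zeta)-\Psi_W(\zeta')=O(\eps)$. Along a further
subsequence, $W$ and $\hat W$ give the required blow-ups. If $\tau<0$,
we exchange them.
\end{proof}

Now we use the order on the common arc of the two blow-ups.

\begin{lem}\label{l:thr}
For arbitrarily large $t$ there are $u$ and $\tilde t\in\R$ such that
for every pair $\pi$
$$\ell_u(\pi)<t\ \Rightarrow\ \tilde\ell_u(\pi)\le\tilde t,\qquad
\ell_u(\pi)>t\ \Rightarrow\ \tilde\ell_u(\pi)\ge\tilde t.$$
\end{lem}

\begin{proof}
Take the blow-ups from Lemma~\ref{l:key} for a sequence $\tau_n\to0$,
and assume that they converge. Then $\Psi_n$ and $\Psi_n^*$ have the
same limit $\Psi$. By~\eqref{e:conj} and the identity theorem,
$\tilde\Psi_n$ and $\tilde\Psi_n^*$ have the same limit $\tilde\Psi$.
Let $u_n\to u_\infty$. Choose $v$ such that a coordinate of $\Psi$ has
no critical points in $J_{u_\infty}(v)$, and a coordinate of
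$\tilde\Psi$ has none in $\tilde J_{u_\infty}(v)$.

For large $n$ the maps $\Psi_n$ and $\tilde\Psi_n$ embed $J_{u_n}(v)$
and $\tilde J_{u_n}(v)$ as arcs. By~\eqref{e:conj} and
Lemma~\ref{l:arc}, applied to $h(\Lambda)\cup\tilde\Lambda$, the map
$h$ sends the first arc onto the second one. So
$h_n=\tilde\Psi_n^{-1}\circ h\circ\Psi_n$ is a homeomorphism between
these intervals. Write $k,\tilde k$ for $k_{u_n},\tilde k_{u_n}$. If
$\om$ begins with $v$, then $h_n(k(\om))=\tilde k(\om)$. In particular
$h_n$ is increasing. If $\om$ begins with $v01$, then
$k(\om)+\tau_n\in J_{u_n}(v)$, and~\eqref{e:conj} for the second
blow-up gives
$$h_n(k(\om)+\tau_n)=\tilde k(\om)+\varphi_n(\tilde k(\om)).$$
Here $\mathrm{id}+\varphi_n$ is the chosen coordinate of
$\tilde\Psi^*_n$, followed by the inverse of that coordinate of
$\tilde\Psi_n$. Thus $\varphi_n'\to0$ uniformly. We conclude that for
$\om,\om'$ beginning with $v01$ the numbers
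\begin{equation}\label{e:sign}
k(\om')-k(\om)-\tau_n\quad\text{and}\quad
\tilde k(\om')-\tilde k(\om)-\varphi_n(\tilde k(\om))
\end{equation}
have the same sign.

Given $t_0>0$, choose words $v_n$ beginning with $v01$ such that the
numbers $\log(|J_{u_n}(v_n)|/\tau_n)$ are bounded and larger than
$t_0$. This is possible by~\eqref{e:r}. Along a subsequence these
numbers converge to some $t$, and $u_nv_n\to u$. Since
$\varphi_n'\to0$, we may also assume that on $\tilde J_{u_n}(v_n)$ the
functions $\varphi_n/|\tilde J_{u_n}(v_n)|$ converge to a constant
$\tilde\tau$. By~\eqref{e:sign}, $0\le\tilde\tau\le1$. Rescale
\eqref{e:sign} by means of~\eqref{e:resc} and pass to the limit. We
see that $e^{-\ell_u(\pi)}>e^{-t}$ implies
$e^{-\tilde\ell_u(\pi)}\ge\tilde\tau$, and that
$e^{-\ell_u(\pi)}<e^{-t}$ implies
$e^{-\tilde\ell_u(\pi)}\le\tilde\tau$. The second implication shows
that $\tilde\tau>0$. Put $\tilde t=-\log\tilde\tau$.
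\end{proof}

\section{Rigidity}\label{sec:rig}

For a word $v$ write $\ell_u(v)=\ell_u(v\iota)=-\log|J_u(v)|$.
By~\eqref{e:resc},
\begin{equation}\label{e:coc}
\ell_u(v\pi)=\ell_u(v)+\ell_{uv}(\pi).
\end{equation}
So $\ell_u(v)$ is a Birkhoff sum of a H\"older function on the full
shift of left-infinite words. For a nonempty word $A$ let
$\ell(A)=\ell_{\dots AA}(A)>0$ be the sum over the corresponding
periodic orbit. We use the theorem of Liv\v sic \cite{Li}: a H\"older
function on the full shift, with values in $\R$ or in a circle, whose
sums over all periodic orbits vanish is the coboundary of a continuous
function.

\begin{lem}\label{l:dense}
For every word $v$ and every $\eta>0$ there is $t_0$ such that, for
every $u$, each interval of length $\eta$ in $[t_0,\infty)$ contains a
number $\ell_u(wv)$.
\end{lem}

\begin{proof}
Suppose that all $\ell(A)$ belong to $p\Z$ for some $p>0$. Then
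$\ell_u(w)=\psi(uw)-\psi(u)$ modulo $p$, with $\psi$ continuous.
Therefore $L_u^n=\ell_u(\alpha_10^n)-\ell_u(\alpha_00^n)$ tends to $0$
modulo $p$ as $n\to\infty$. Let $u$ and $\hat u$ end with $0v_0$ and
$1v_0$, where $v_0$ is long. By Lemma~\ref{l:rough}, the numbers
$|L_u^n-L_{\hat u}^n|$ stay in a compact subset of $(0,p)$, a
contradiction.

So the numbers $\ell(A)$ generate a dense subgroup of $\R$. Choose
$A_1,\dots,A_j$ such that the group generated by the $\ell(A_i)$ meets
every interval of length $\eta/2$. Since $\ell(A_i)>0$, for each $N$
the sums $\sum n_i\ell(A_i)$ with all $n_i\ge N$ meet every such
interval far enough to the right. By H\"older continuity, the
difference
$$\ell_u(A_1^{n_1}\cdots A_j^{n_j}v)-\sum n_i\ell(A_i)$$
converges uniformly to a bounded function of $u$ as
$\min n_i\to\infty$. The lemma follows.
\end{proof}

{\bf Periodic points.} For a nonempty word $A$ the functions $g_{A^n}$
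converge. The limit graph is a local unstable manifold of a saddle
$P_A$ fixed by $F^{2|A|}$. These are the periodic points of a
horseshoe of $F^2$. In particular, $P_0=X$, and $P_1$ has period two.
The unstable eigenvalue of $DF^{2|A|}(P_A)$ has absolute value
$\lim|G_{A^n}'(0)|^{-1/n}$, and its sign is given by the parity of the
number of letters $1$ in $A$. The product of the two eigenvalues is
$b^{2|A|}$. The arcs $F^{-2n|A|}(\gamma_{A^{2n}})$ converge to $P_A$,
so a conjugacy normalized as in Lemma~\ref{l:code} maps $P_A$ to
$\tilde P_A$.

\begin{theorem}\label{t:main}
Let $F$ and $\tilde F$ be Collet -- Eckmann maps from the class of
Section~\ref{sec:pre}. Assume that there is a conjugacy, or only a
matching, between them. Then $k_u=\tilde k_u$ for all $u$,
$|b|=|\tilde b|$, and for every $A$ the saddles $P_A$ and $\tilde P_A$
have the same eigenvalues. In the case of a conjugacy, $b=\tilde b$.
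\end{theorem}

\begin{proof}
Take $u_j$, $t_j\to\infty$ and $\tilde t_j$ from Lemma~\ref{l:thr}.
For a fixed $A$ the difference $\ell_u(A^n)-n\ell(A)$ is bounded in
$u$ and $n$, and the same holds for $\tilde F$. Using the pairs
$A^n\iota$ in Lemma~\ref{l:thr}, we get
$\tilde t_j/t_j\to\tilde\ell(A)/\ell(A)$. So this ratio is a number
$\kappa>0$ independent of $A$. By the theorem of Liv\v sic,
$$\tilde\ell_u(v)-\kappa\ell_u(v)=\psi(uv)-\psi(u)$$
for some continuous $\psi$. Put
$e_u(\pi)=\tilde\ell_u(\pi)-\kappa\ell_u(\pi)+\psi(u)$.
By~\eqref{e:coc}, $e_u(v\pi)=e_{uv}(\pi)$.

Fix $u$, $\pi$ and $\eta>0$, and let $v$ be a long ending of $u$. By
Lemma~\ref{l:dense} and~\eqref{e:coc}, for large $j$ there are words
$w^-,w^+$ with
$$t_j-\eta<\ell_{u_j}(w^-v\pi)<t_j<\ell_{u_j}(w^+v\pi)<t_j+\eta.$$
Since $v$ is long, both numbers $e_{u_j}(w^\pm v\pi)$ are within
$\eta$ of $e_u(\pi)$. By Lemma~\ref{l:thr}, $\tilde t_j$ lies between
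the two numbers $\tilde\ell_{u_j}(w^\pm v\pi)$. Therefore
$$|\tilde t_j-\kappa t_j+\psi(u_j)-e_u(\pi)|\le(\kappa+1)\eta.$$
Thus $e_u(\pi)=\lim_j(\tilde t_j-\kappa t_j+\psi(u_j))$ does not
depend on $u$ or $\pi$. Since $e_u(\iota)=\psi(u)$, we get
$\tilde\ell_u=\kappa\ell_u$. For $x=k_u(01)\in(0,1)$ this gives
$\tilde k_u(01)=x^\kappa$ and $1-\tilde k_u(01)=(1-x)^\kappa$. Hence
$\kappa=1$ and $\tilde k_u=k_u$.

In particular $r_v\asymp\tilde r_v$ for all $v$. Let $u$ and $\hat u$
end with $0v$ and $1v$. Apply Lemma~\ref{l:rough}(b) to $F$ and
Lemma~\ref{l:rough}(a) to $\tilde F$, with the same pairs:
$$|G_v'(0)|\le C|L_u-L_{\hat u}|=C|\tilde L_u-\tilde L_{\hat u}|
\le C^2|\tilde G_v'(0)|.$$
By symmetry, $|G_v'(0)|\asymp|\tilde G_v'(0)|$. Since
$r_v=b^{2|v|}|G_v'(0)|$, we get $|b|=|\tilde b|$. Taking $v=A^n$, we
get the equality of the eigenvalues. Finally, the sign of $b$ tells
whether $F$ reverses orientation, and a conjugacy preserves this
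property.
\end{proof}

\begin{theorem}\label{t:henon}
Let $(a,b),(\tilde a,\tilde b)\in\WY$. If $H_{a,b}$ and
$H_{\tilde a,\tilde b}$ are topologically conjugate on the plane or on
neighborhoods of their attractors, or if there is a matching between
them, then $(a,b)=(\tilde a,\tilde b)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:wy} we can apply Theorem~\ref{t:main}. The eigenvalues
of $DF(X)$ are $-\lambda$ and $b/\lambda$, with the same $\lambda>1$
for both maps. The equation of the fixed point gives
\begin{equation}\label{e:a}
4a=(\lambda-b/\lambda)^2+2(1-b)(\lambda-b/\lambda).
\end{equation}
So if $\tilde b=b$, then $\tilde a=a$. Suppose that $\tilde b=-b$.
Then~\eqref{e:a} gives $\tilde a-a=b(1+\lambda+1/\lambda)$. The trace
of $DF^2(P_1)$ equals $4(1-b)^2-4a+2b$, and it is the same for both
maps, so $\tilde a-a=3b$. This forces $\lambda=1$, a contradiction.
\end{proof}

For the last theorem, and only there, we need the kneading theory of
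\cite[Theorems~1.1--1.3]{BS}. In that paper the kneading set of a map
with parameters in $\WY$ is the set of bi-infinite itineraries of the
images of the critical points lying on $W^u$. It is proved there that
the kneading set determines all itineraries, and that if two kneading
sets coincide, then identifying points with equal itineraries
conjugates the two maps on their attractors.

\begin{theorem}\label{t:knead}
H\'enon maps with different parameters in $\WY$ have different
kneading sets.
\end{theorem}

\begin{proof}
By the proof of Lemma~\ref{l:wy}, $T_w$ is the image of a critical
point on $W^u$. The backward itinerary of this critical point is given
by $w$, in the same way for both maps. Hence, if the kneading sets
coincide, the above conjugacy sends every $T_w$ to $\tilde T_w$. It is
then a matching, and Theorem~\ref{t:henon} applies.
\end{proof}

\end{document}
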